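# Local factorization for regular local rings of dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ and $S$ be birationally equivalent regular local rings of dimension three, essentially of finite type over an excellent domain, and let $V$ be a valuation ring dominating both. We prove that some regular local ring dominated by $V$ is an iterated monoidal transform of both $R$ and $S$. This is Abhyankar's local factorization conjecture in dimension three, which was known in equal characteristic zero. We make no assumption on the characteristic, the residue fields or the valuation.

## 1. Introduction

Let $R$ be a regular local ring. When $\dim R=2$, a theorem of Zariski and Abhyankar [1] says that every 2-dimensional regular local overring of $R$ is reached by quadratic transforms. These overrings therefore form a tree, whose topology and intersections are studied by Heinzer, Loper and Olberding in [9]. That theory rests on one fact: two such overrings dominated by the same valuation ring lie on a single quadratic sequence.

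In dimension three this fails even if monoidal transforms are allowed, as Sally [15] and Shannon [17] showed. Abhyankar's local factorization conjecture asserts that the two rings can still be brought together by transforming both. We prove this in dimension three.

**Theorem 1.1.** *Let $R$ and $S$ be regular local rings of dimension at most three with the same quotient field $F$, essentially of finite type over an excellent subring $D$ of $F$. Let $V$ be a valuation ring of $F$ that dominates both. Then there is a regular local ring that is obtained from each of $R$ and $S$ by finitely many monoidal transforms along $V$.*

The closest earlier results are the following.

1. Christensen [3] treated monomial extensions in dimension three. Cutkosky [6] proved the theorem over fields of characteristic zero.
2. In characteristic zero, the conjecture holds in all dimensions by Cutkosky's local monomialization [7] and Karu's toric theorem [10]. Global weak factorization is also known there [2], and global strong factorization for threefolds has recently been announced [20].
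3. In positive characteristic, local monomialization of generically finite extensions is false, already in dimension two [8].

To our knowledge, Theorem 1.1 was open in positive and in mixed characteristic.

The main case is that of rational rank one, treated in Sections 3–6. We replace regular local rings by valuations whose graded rings are polynomial rings in two variables. We call these valuations bidiscs.

Theorem 4.3 shows that a variable of one bidisc becomes a polynomial in a single variable on every later bidisc. This is where birationality enters. Theorem 5.3 deduces that a sequence of modifications of one bidisc can be followed on another without overshooting. Some of these modifications are weighted blowups, and Proposition 6.1 removes them by descent on a degree. Section 7 treats the other valuations, and Section 8 gives an example and consequences.

Our modifications are a two-variable form of MacLane's augmented valuations [12], viewed through graded rings as in Vaquié [18]. Comparing affine planes over a DVR by successive modifications goes back to Sathaye [16], in characteristic zero. The Abhyankar–Moh theorem behind that work fails in characteristic $p$. We use instead the theorem of Russell and Sathaye on generic fibers.

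## 2. Notation and Terminology

Fix a field $F$ and a valuation ring $V$ of $F$ with valuation $v$. Local subrings of $F$ are assumed to have quotient field $F$. The maximal ideal and residue field of a local ring $T$ are $\mathfrak m_T$ and $\kappa_T$. *Parameters* are elements forming part of a regular system of parameters.

Let $T$ be a regular local ring dominated by $V$, and let $\mathfrak p\ne0$ be a prime with $T/\mathfrak p$ regular. Choose $e\in\mathfrak p$ of least value. The *monoidal transform along $V$ with center $\mathfrak p$* is the localization of $T[\mathfrak p/e]$ at the center of $V$. A *transform* of $T$ is the result of finitely many such operations.

**Facts 2.1.** Let $T$ be as above.

1. *Embedded resolution* [4, Theorem 0.3 and the discussion following it]. Assume $T$ is excellent and $\dim T\le3$. Let $0\ne a\in T$, and let $b$ be a possibly empty product of parameters. There are monoidal transforms $T=T_0\subseteq\dots\subseteq T_n$, with centers $\mathfrak p_j$, and regular systems of parameters $\mathbf x_j$ of $T_j$, such that:
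   - $\mathfrak p_j$ is generated by part of $\mathbf x_j$;
   - $b\,\mathfrak p_0\cdots\mathfrak p_{j-1}T_j$ is generated by a monomial in $\mathbf x_j$, whose factors we call *boundary parameters*;
   - $aT_n$ is generated by a monomial in $\mathbf x_n$.
2. Every nonzero element of $T$ is a finite sum of distinct monomials in a given regular system of parameters, with unit coefficients [5, §2.1].
3. Let $T'$ be a local ring essentially of finite type over $T$ and dominating $T$. Then $\dim T'=\dim T-\operatorname{trdeg}_{\kappa_T}\kappa_{T'}$. If the dimensions agree and $\mathfrak m_TT'$ is $\mathfrak m_{T'}$-primary, then $T'=T$ by Zariski's Main Theorem.
4. If $\dim T=2$, every 2-dimensional regular local ring dominating $T$ is an iterated quadratic transform of $T$ [1, Theorem 3].
5. Let two nonsingular cones contain a real vector with rationally independent coordinates. Then smooth star subdivisions along this vector lead from both to a common cone [10, Theorem 0.2]; see [3] for dimension three.

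**Facts 2.2.** Let $K$ be any field and let $\Theta\in K[H,Z]$ be nonconstant. Call $\Theta$ a *coordinate* if $K[H,Z]=K[\Theta,\Theta']$ for some $\Theta'$.

1. If $K[H,Z]\otimes_{K[\Theta]}K(\Theta)$ is a polynomial ring in one variable over $K(\Theta)$, then $\Theta$ is a coordinate [14, 2.4.2].
2. Let $\Theta$ be a coordinate, and put $n=\deg_H\Theta$ and $m=\deg_Z\Theta$. If $1\le n\le m$, then $n$ divides $m$ and
$$\Theta=c\,(H-c'Z^{m/n})^n+\sum_{i/n+j/m<1}c_{ij}H^iZ^j,\qquad c,c'\in K^\times .$$
This is a form of the Jung–van der Kulk theorem [11], [13].

Let $x_1,\dots,x_n$ be parameters of $T$, with $v(x_i)\ge v(x_j)$ and $i\neq j$. An *elementary transform* is the monoidal transform with center $(x_i,x_j)$. We replace $x_i$ by $x_i/x_j$ in the list, deleting it if it is a unit. The new list again consists of parameters. The next lemma is standard and goes back to Zariski [19].

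**Lemma 2.3.** *A Laurent monomial of nonnegative value becomes a unit times a monomial after finitely many elementary transforms. Hence if $T$ is excellent and $\dim T\le3$, every finite subset of $V$ lies in a transform of $T$.*

*Proof.* Suppose exponents of both signs occur. Let $p$ and $-q$ be the largest and the smallest, and transform at a pair of parameters carrying them. One of the two exponents is replaced by $p-q$, which lies strictly between them. So after finitely many steps all exponents have one sign, and the condition on the value makes them nonnegative. The second assertion follows with Fact 2.1.1. ∎

## 3. Augmented valuations

In Sections 3–6 all valuations of $F$ take values in $\mathbb Q$. We call $w$ *discrete* if its value group $\Gamma_w$ is cyclic. For a subring $B$ with quotient field $F$, let $\operatorname{gr}_wB$ be the associated graded ring, and let $\operatorname{in}_wb$ be the initial form of $b$. We call the grading *weight*, and reserve *degree* for polynomials.

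If $w\le u$ on $B$, there is a natural graded homomorphism $\operatorname{gr}_wB\to\operatorname{gr}_uB$. It sends $\operatorname{in}_wb$ to $\operatorname{in}_ub$ if $w(b)=u(b)$, and to $0$ otherwise. It is injective only if $w=u$.

**Lemma 3.1.** *Let $w\le t$ on $B$, with $w$ discrete. Let $\phi\in B$ have prime initial form $\Pi=\operatorname{in}_w\phi$, and let $\gamma$ be rational with $w(\phi)<\gamma\le t(\phi)$. There is a least valuation $w'=[w;\phi,\gamma]$ on $B$ with $w'\ge w$ and $w'(\phi)\ge\gamma$. It is discrete, $w'(\phi)=\gamma$, and*
$$\operatorname{gr}_{w'}B=(\operatorname{gr}_wB/\Pi)[H]$$
*is a polynomial ring in $H=\operatorname{in}_{w'}\phi$.*

*Proof.* To an expression $b=\sum b_i\phi^i$ with $b_i\in B$ attach its *weight* $\lambda=\min(w(b_i)+i\gamma)$. Its *form* is $\sum(\operatorname{in}_wb_i\bmod\Pi)H^i$, summed over the indices attaining $\lambda$.

We claim that every expression of $0$ has form zero. Put $c_i=-\sum_{j\ge i}b_j\phi^{j-i}$, so that $c_0=0$ and $b_i=\phi c_{i+1}-c_i$. If $w(c_i)>\lambda-i\gamma$, then
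$$w(c_{i+1})\ge\lambda-i\gamma-w(\phi)>\lambda-(i+1)\gamma .$$
Thus $w(c_i)>\lambda-i\gamma$ for all $i$. At an index attaining $\lambda$ we get $\operatorname{in}_wb_i=\Pi\operatorname{in}_wc_{i+1}$, which proves the claim.

Now let $b\ne0$. The weights of its expressions lie in a cyclic group and are at most $t(b)$. Let $w'(b)$ be the largest. An expression with form zero can be improved: write each $b_i$ attaining $\lambda$ as $\phi c+c'$ with $w(c')>w(b_i)$, and move $c$ to the next coefficient. By the claim, an expression with nonzero form has the largest weight, and its form depends only on $b$.

Forms multiply, and they lie in a domain. So $w'$ is a valuation whose initial forms are these forms. Minimality is clear from the definition. ∎

By minimality, $[[w;\phi,\gamma];\phi,\gamma']=[w;\phi,\gamma']$ when $\gamma<\gamma'\le t(\phi)$.

A *graded field* is a graded domain whose nonzero homogeneous elements are units. A graded domain integral over a graded field is a graded field. A graded field whose weights form a nonzero cyclic group is a Laurent polynomial ring over a field.

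**Setting 3.2.** Through Section 6, $R$ is an excellent 3-dimensional regular local ring dominated by $V$, the values of $v$ lie in $\mathbb Q$, and $\kappa_V$ is algebraic over $\kappa_R$. Every transform of $R$ then has dimension three.

Let $\mathfrak m_R=(x,y,z)R$ and $A=R[1/x]$. Inequalities between valuations refer to $A$ unless stated otherwise. Let $\mathcal W$ be the set of discrete valuations $w\le v$ that are nonnegative on $R$. For $w\in\mathcal W$ we use the following notation.

1. $G_w=\operatorname{gr}_wA$, and $\mathfrak P_w$ is the kernel of $G_w\to\operatorname{gr}_vA$. The ring $\operatorname{gr}_vA$ is integral over $k_0=\kappa_R[X^{\pm1}]$, where $X$ is the initial form of $x$. Hence $G_w/\mathfrak P_w$ is a graded field.
2. $\Gamma_w^*$ is the group of weights of $G_w/\mathfrak P_w$. We call $w$ *regular* if $\Gamma_w^*=\Gamma_w$.
3. $T_w=\{a/b: a,b\in A,\ b\neq 0,\ w(a)\ge w(b)=v(b)\}$. This is a local ring dominated by $V$.
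4. $w$ is *realized* if $T_w$ is a regular local ring with a parameter $\xi$ such that $w=v(\xi)\operatorname{ord}_\xi$. In that case $w$ is regular and $A\subseteq T_w[1/\xi]$.

**Lemma 3.3.** *Let $w\in\mathcal W$ be regular, and let $w'=[w;\phi,\gamma]$ with $\gamma\le v(\phi)$. Then $w'$ is regular if and only if $\gamma=v(\phi)$ or $\gamma\in\Gamma_w$. If $w'$ is not regular, then $\Gamma^*_{w'}=\Gamma_w$.*

*Proof.* We have $\Gamma_w\subseteq\Gamma_{w'}^*\subseteq\Gamma_{w'}=\Gamma_w+\mathbb Z\gamma$. If $\gamma=v(\phi)$, then $\gamma\in\Gamma^*_{w'}$. Otherwise $H\in\mathfrak P_{w'}$, so $G_{w'}/\mathfrak P_{w'}$ is a quotient of $G_w$ and $\Gamma^*_{w'}=\Gamma_w$. ∎

Proposition 3.4 turns regular augmentations into monoidal transforms.

**Proposition 3.4.** *In Lemma 3.3, assume that $w$ is realized, $w'$ is regular, and $G_w/\Pi$ is a regular ring. Then $w'$ is realized and $T_{w'}$ is a transform of $T_w$.*

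*Proof.* Put $T=T_w$, $\bar T=T/\xi T$, $e=v(\xi)$ and $\eta=\phi/\xi^{w(\phi)/e}$. The localization of $G_w$ at the homogeneous elements outside $\mathfrak P_w$ is $\bar T[(\operatorname{in}_w\xi)^{\pm1}]$. In this ring $\Pi$ is an associate of the image of $\eta$, which is a nonzero nonunit of $\bar T$. So $T/(\xi,\eta)$ is regular and $\xi,\eta$ are parameters of $T$. Also $w'$ has center $(\xi,\eta)$ on $T$, and $T/(\xi,\eta)$ embeds in the quotient field of $G_w/\Pi$.

We have $w'(\xi)=e$ and $0<w'(\eta)\le v(\eta)$. By Lemma 3.3 there are two cases.

- If $w'(\eta)=v(\eta)$, apply elementary transforms to $\xi,\eta$ until a unit $\eta'$ appears. Let $\xi'$ be the remaining parameter.
- Otherwise $w'(\eta)=me$ for an integer $m$. Then $m$ elementary transforms give $\xi'=\xi$ and $\eta'=\eta/\xi^m$.

In both cases we obtain a transform $T'$ of $T$ that is a localization of $T[\xi',\eta']$. The element $\xi'$ is a parameter of $T'$, and $\xi$ is a unit times a power of $\xi'$. Moreover $w'(\xi')=v(\xi')$ and $w'(\eta')=0$.

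Since $H$ is transcendental over $G_w/\Pi$, the $w'$-residue of $\eta'$ is transcendental over $T/(\xi,\eta)$. The ring $T[\xi',\eta']/(\xi')$ is generated over $T/(\xi,\eta)$ by $\eta'$. So $w'$ has center $(\xi')$ on $T[\xi',\eta']$, and $w'=v(\xi')\operatorname{ord}_{\xi'}$.

By definition $T_{w'}$ contains $T$, $\xi'$ and $\eta'$, so it contains $T'$. Conversely, $A\subseteq T'[1/\xi']$, and an element $b\in A$ with $w'(b)=v(b)$ is a power of $\xi'$ times a unit of $T'$. Hence $T_{w'}\subseteq T'$. ∎

**Construction 3.5.** The valuation $v(x)\operatorname{ord}_x$ is realized, with local ring $R$ and graded ring $(R/xR)[X^{\pm1}]$. Augment it at $y$ with value $v(y)$, and then at $z$ with value $v(z)$. Call the result $w_R$. Then $G_{w_R}=k_0[Y,Z]$, the valuation $w_R$ is realized, and $T_{w_R}$ is a transform of $R$.

## 4. The bidiscs of a 3-dimensional regular local ring

**Definition 4.1.** A *bidisc* is a valuation $w\in\mathcal W$ dominating $R$ such that $G_w=k_w[Y,Z]$ is a polynomial ring in homogeneous elements over a graded field $k_w$ finite over $k_0$.

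1. A *variable* is a member of any such pair $Y,Z$. Elements of $k_w$ are *constants*. A homogeneous element is *univariate* if it lies in $k_w[Y]$ for some variable $Y$.
2. For a variable $Y$, the ideal $\mathfrak P_w\cap k_w[Y]$ is generated by a homogeneous prime $\Pi_Y$. A *step in the direction $Y$* is an augmentation $w'=[w;\phi,\gamma]$ with $\operatorname{in}_w\phi=\Pi_Y$ and $\gamma\le v(\phi)$. It is *full* if $\gamma=v(\phi)$. The result is a bidisc, with
$$k_{w'}=k_w[Y]/\Pi_Y,\qquad G_{w'}=k_{w'}[H,Z].$$
3. A *descendant* of $w$ is obtained from $w$ by finitely many steps, possibly none. It is a *regular descendant* if all the bidiscs in the sequence are regular.

If $w$ is realized and $u$ is a regular descendant of $w$, then $u$ is realized and $T_u$ is a transform of $T_w$, by Proposition 3.4.

If $w\le u$ are bidiscs, then $k_w$ embeds in $k_u$. We write $[k_u:k_w]$ for the degree of the extension of quotient fields. If $w\ne u$, the image of $G_w$ in $G_u$ has transcendence degree at most one over $k_0$.

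**Lemma 4.2.** *Let $k[H,Z]$ be the graded ring of a bidisc, and let $\Theta$ be a homogeneous element that is a coordinate over the quotient field of $k$.*

1. *$\Theta$ is a variable.*
2. *Suppose the weight of $H$ is not in the group generated by the weights of $k[Z]$, and $\Theta\notin k[Z]$. Then $\Theta=cH^n+(\text{terms of total degree}<n)$, with $0\ne c\in k$ and $n\ge1$. If also $\Theta\notin k[H]$, then $0<\deg\Theta(0,Z)<n$.*

*Proof.* If $\Theta$ involves only one of $H$ and $Z$, it is linear and both assertions are clear. Otherwise put $n=\deg_H\Theta$ and $m=\deg_Z\Theta$.

Suppose $n\le m$, and apply Fact 2.2.2. Both $c$ and $c\,c'^n$ are homogeneous units of the normal ring $k$, so $c'$ is one as well. Hence $H-c'Z^{m/n}$ is homogeneous. Taking it as a new variable lowers $\deg_Z\Theta$. Item 1 follows by symmetry and induction on $m+n$.

Under the hypothesis of item 2, $H-c'Z^{m/n}$ cannot be homogeneous. So $n>m$, and item 2 follows from Fact 2.2.2 with $H$ and $Z$ exchanged. ∎

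Theorem 4.3 is the central point of the paper.

**Theorem 4.3.** *Let $u$ be a bidisc, let $B$ be an overring of $R$ with $\operatorname{gr}_uB=G_u$, and let $w$ be a discrete valuation with $w\le u$ on $B$. Suppose that $\operatorname{gr}_wB=k[U,U']$ is a polynomial ring in homogeneous elements over a graded field $k$, and that $k_u$ is algebraic over the image of $k$. Then the image $P$ of $U$ in $G_u$ is univariate.*

*Proof.* Write $G_u=k_u[Y,Z]$. We may assume that $P$ is nonconstant, so that $k[U]$ embeds in $G_u$. Let $B'$ be the localization of $B$ at the nonzero elements whose $w$-initial forms lie in $k[U]$. Then $w\le u$ on $B'$, and $\operatorname{gr}_wB'=L[U']$ for a graded field $L$. The ring $\operatorname{gr}_uB'$ is the localization of $G_u$ at the nonzero homogeneous elements of $k[P]$.

*Claim: $\operatorname{gr}_uB'=L'[H]$ is a polynomial ring over a graded field $L'$ finite over $L$.*

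Start with $w_0=w$. Suppose that $w_j\le u$ on $B'$ and $\operatorname{gr}_{w_j}B'=L_j[H_j]$, where $L_j$ is a graded field finite over $L$. If $w_j\ne u$, the kernel of the map to $\operatorname{gr}_uB'$ is generated by a homogeneous prime $\operatorname{in}_{w_j}\phi_j$. By Lemma 3.1, $w_{j+1}=[w_j;\phi_j,u(\phi_j)]$ has the same properties. Moreover $w_{j+1}(b)>w_j(b)$ whenever $w_j(b)<u(b)$.

All values lie in the cyclic group $\Gamma_w+\Gamma_u$. If the sequence were infinite, some $w_j$ would therefore agree with $u$ on lifts of $Y$ and $Z$. The image of $L_j[H_j]$ would then contain $Y$ and $Z$. This is impossible, since that image is algebraic over $k[P]$. So $w_j=u$ for some $j$, which proves the claim.

Let $C=G_u\cap L'$, the set of elements of $G_u$ of degree zero in $H$. This graded ring contains $k_u[P]$ and has transcendence degree one over $k_u$. It contains every factor in $G_u$ of each of its nonzero elements.

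The prime $\mathfrak q=C\cap(Y,Z)G_u$ contains $P-P(0,0)$. So it contains a homogeneous irreducible factor $\Theta$ of this element. The primes $\Theta C\subseteq\mathfrak q$ are nonzero and meet $k_u$ in zero, so they are equal. Thus each $c\in C$ equals $c(0,0)+\Theta c_1$ with $c_1\in C$. Induction on total degree gives $C=k_u[\Theta]$.

Inverting the nonzero elements of $C$ turns $G_u$ into a polynomial ring in $H$ over the quotient field of $C$. By Fact 2.2.1 and Lemma 4.2, $\Theta$ is a variable. Finally, $P\in k_u[\Theta]$. ∎

**Notation 4.4.** Let $u$ be a bidisc.

1. A nonzero $a\in A$ is *straight on $u$* if $\operatorname{in}_{u'}a$ is univariate for every bidisc $u'\ge u$.
2. An element of $F^\times$ is *settled at $u$* if it is a quotient of elements of $A$ with constant initial forms. It is then settled at every bidisc $u'\ge u$, and $u$, $u'$, $v$ agree on it.
3. $A_u$ is the localization of $A$ at its settled elements. We have $\operatorname{gr}_uA_u=G_u$, and $u\le u'\le v$ on $A_u$ for every bidisc $u'\ge u$.

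**Corollary 4.5.**

1. *If $[w;\phi,\gamma]$ is a step from a bidisc $w$, then $\phi$ is straight on $w$.*
2. *Let $T\subseteq A_u$ be a transform of $R$ dominated by a bidisc $u$. Let $\mathfrak m_T=(\xi,f,g)$, with $\xi$ settled at $u$. Write $f=a/b$, with $a,b\in A$ and $b$ settled at $u$. Then $a$ is straight on $u$.*

*Proof.* For item 1, let $u\ge w$ be a bidisc. If $u(\phi)=w(\phi)$, then $\operatorname{in}_u\phi$ is a polynomial in the image of a variable of $G_w$. Otherwise it is the image of the variable $H$ of $[w;\phi,u(\phi)]\le u$. In either case Theorem 4.3 applies with $B=A$.

The hypotheses of item 2 pass to every bidisc $u'\ge u$. So it suffices to show that $\operatorname{in}_uf$ is univariate. Let $B=T[1/\xi]\subseteq A_u$. The ring $k_u\cap\operatorname{gr}_uB$ is integral over $\kappa_R[(\operatorname{in}_u\xi)^{\pm1}]$. It is thus a graded field, and it contains $X^{-1}$. As $G_u=(\operatorname{gr}_uR)[X^{-1}]$, we get $\operatorname{gr}_uB=G_u$.

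Augment $u(\xi)\operatorname{ord}_\xi$ on $B$ at $f$ and then at $g$, with values $u(f)$ and $u(g)$. The resulting graded ring is a polynomial ring in the initial forms of $f$ and $g$ over $\kappa_T[(\operatorname{in}\xi)^{\pm1}]$. Theorem 4.3 applies. ∎

## 5. The descendants of a bidisc

**Construction 5.1.** Let $a$ be straight on $u$, and let $\gamma$ be rational with $u(a)<\gamma\le v(a)$. Then $P=\operatorname{in}_ua$ lies in $\mathfrak P_u\cap k_u[\Theta]$ for some variable $\Theta$. Write $P=Q\,\Pi_\Theta^\mu$, with $\mu\ge1$ and $Q\notin\mathfrak P_u$. Choose any $h\in A$ with $\operatorname{in}_uh=\Pi_\Theta$.

There is an expression $a=\sum_{i=0}^\mu a_ih^i$, with $a_i\in A$ and $\operatorname{in}_ua_\mu=Q$, such that for each $i<\mu$:

- $u(a_ih^i)>u(a)$;
- either $\Pi_\Theta\nmid\operatorname{in}_ua_i$ or $u(a_ih^i)>v(a)$.

To obtain it, start from $a=a_\mu h^\mu+a_0$ and treat $i=0,\dots,\mu-1$ in turn. While the second condition fails, write $a_i=hc+c'$ with $u(c')>u(a_i)$, and move $c$ to the next coefficient. This stops because $u$ is discrete.

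Put $\ell(s)=\min_i(u(a_i)+is)$. For $s$ slightly larger than $u(h)$, only $i=\mu$ attains the minimum. Let $s_1$ be the least $s>u(h)$ at which either $\ell(s)=\gamma$ or another index attains the minimum.

Let $t$ be any valuation with $u\le t\le v$ and $t(a)\ge\gamma$. We show that $t(h)\ge s_1$. The kernel of $G_u\to\operatorname{gr}_tA$ contains $P$ but not $Q$. So $t(h)>u(h)$ and $t(a_\mu)=u(a_\mu)$. If $t(h)<s_1$, then $a_\mu h^\mu$ is the unique term of least $t$-value. This gives $t(a)=\ell(t(h))<\gamma$, a contradiction.

Taking $t=v$ shows that $u_1=[u;h,s_1]$ is a step. We call it a *basic step* for $(a,\gamma)$. It has the following properties, of which (b) and (c) come from the description of initial forms in the proof of Lemma 3.1.

- **(a)** $u_1(a)\le\gamma$, and $u_1\le t$ for every $t$ as above.
- **(b)** $\operatorname{in}_{u_1}a$ has degree $\mu$ in $H$, with constant leading coefficient, and $\mu\,[k_{u_1}:k_u]\le\deg_\Theta P$.
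- **(c)** If $u_1(a)<\gamma$, then $\operatorname{in}_{u_1}a$ is not a constant multiple of $H^\mu$.

**Lemma 5.2.** *Every sequence of basic steps for $(a,\gamma)$ is finite.*

*Proof.* Suppose $u_0,u_1,\dots$ is infinite. Let $P_j,\Theta_j,\mu_j$ be the data at $u_j$, and put $d_j=\deg_{\Theta_j}P_j$. By (b), $d_{j+1}\le\mu_j\le d_j$. So for large $j$ all these numbers equal one integer $\mu$.

For such $j$, $P_{j+1}$ is a constant times $\Pi_{\Theta_{j+1}}^\mu$. By (b) and (c), $\Pi_{\Theta_{j+1}}$ is a constant times $H+p(Z)$ with $p\ne0$. Homogeneity puts the weight of $H$ in $\Gamma_{u_j}$, so $\Gamma_{u_{j+1}}\subseteq\Gamma_{u_j}$. The numbers $u_j(a)$ then increase strictly in a fixed cyclic group while staying below $\gamma$. This is impossible. ∎

**Theorem 5.3.** *Let $w\le u\le t$ be bidiscs. If $t$ is a descendant of $w$, then $t$ is a descendant of $u$.*

*Proof.* Let $w=w_0,\dots,w_n=t$ be the steps, with $w_{j+1}=[w_j;\phi_j,\gamma_j]$. We construct descendants $u_j$ of $u$ with $w_j\le u_j\le t$, starting from $u_0=u$.

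By Corollary 4.5, $\phi_j$ is straight on $u_j$. Take basic steps for $(\phi_j,\gamma_j)$ as long as the value of $\phi_j$ is less than $\gamma_j$. By Lemma 5.2 this ends at some $u_{j+1}$. Property (a) gives $u_{j+1}\le t$, and Lemma 3.1 gives $w_{j+1}\le u_{j+1}$. At the end, $u_n=t$. ∎

Basic steps need not preserve regularity. We therefore need a version of them that leaves at most one nonregular step outstanding.

**Notation 5.4.** Let $u_0$ be a regular bidisc. A *semiregular descendant* of $u_0$ is either a regular descendant, or a nonregular bidisc $u=[u^-;h,s]$ obtained by one step from a regular descendant $u^-$.

In the second case we fix this presentation and write $G_u=k_u[H_u,Z_u]$, where $H_u=\operatorname{in}_uh$ and $k_u[Z_u]$ is the image of $G_{u^-}$. By Lemma 3.3, the weights of $k_u[Z_u]$ lie in $\Gamma_u^*$ and the weight of $H_u$ does not. So Lemma 4.2.2 applies. The *completion* $[u^-;h,v(h)]=[u;h,v(h)]$ is a regular descendant of $u_0$.

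If $u$ is nonregular, $\deg_u$ denotes total degree in $H_u,Z_u$. If $u$ is regular and $P\in k_u[\Theta]$ for a variable $\Theta$, put $\deg_uP=\deg_\Theta P$. This is well defined, because for nonconstant $P$ the ring $k_u[\Theta]$ is the algebraic closure of $k_u[P]$ in $G_u$.

**Lemma 5.5.** *Let $u$ be a semiregular descendant of $u_0$, and let $a$ be straight on $u$ with $u(a)<v(a)$. There is a descendant $u'$ of $u$ that is a semiregular descendant of $u_0$ and satisfies*
$$u'(a)=v(a),\qquad 0<[k_{u'}:k_u]\deg_{u'}(\operatorname{in}_{u'}a)\le\deg_u(\operatorname{in}_ua).$$
*If $u$ is nonregular and $\operatorname{in}_ua$ is a constant times $H_u$, then also $u'\le t$ for every bidisc $t\ge u$ with $t(a)=v(a)$.*

*Proof.* While $u(a)<v(a)$, put $P=\operatorname{in}_ua$ and replace $u$ as follows.

1. If $u$ is regular, take a basic step for $(a,v(a))$.
2. If $u=[u^-;h,s]$ is nonregular and $P\in k_u[H_u]$, take a basic step for $(a,v(a))$ using this same $h$. The result is again one step from $u^-$.
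3. If $u$ is nonregular and $P\notin k_u[H_u]$, pass to the completion.

Each move yields a semiregular descendant of $u_0$. We check the inequality for each move.

After move 1 or 2, the new initial form has degree $\mu\ge1$ in $H$. Its degree in the sense of Notation 5.4 is at most $\mu$. This is clear in the regular case, and follows from Lemma 4.2.2 otherwise. Property (b) now gives the inequality.

Move 3 leaves $k_u$ unchanged. By Lemma 4.2.2, $P(0,Z_u)$ is nonconstant, so it is the new initial form. Its degree is at most $\deg_uP$, and is strictly smaller if $P$ involves $H_u$.

Any occurrence of move 3 other than as the first move follows move 1 or 2, and so lowers the degree strictly. Thus move 3 occurs finitely often, and the process stops by Lemma 5.2.

In the last assertion, the first move is move 2 and the degree is always $1$. So move 3 never occurs, and property (a) applies at every move. ∎

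**Remark 5.6.** Let $u$ be a regular bidisc with $G_u=k_u[Y,Z]$. Full steps in the direction $Y$ and then $Z$ give a regular descendant $u^\sharp$. The map $G_u\to G_{u^\sharp}$ has image $k_{u^\sharp}$, so its kernel is $\mathfrak P_u$. Hence a nonzero $c\in A_u$ is settled at $u^\sharp$ if $u(c)=v(c)$, and otherwise $u^\sharp(c)>u(c)$.

Consequently, let $B\subseteq A_u$ be a ring on which $u\ge0$. Then the localization of $B$ at the center of $V$ lies in $A_{u^\sharp}$ and is dominated by $u^\sharp$.

Embedded resolution now shows that regular descendants are cofinal.

**Proposition 5.7.** *Any finitely many elements of $F^\times$ are settled at some regular descendant of $w_R$.*

*Proof.* Factors of a constant are constants, so it suffices to settle one nonzero $a\in R$. Take $R=T_0\subseteq\dots\subseteq T_n$ as in Fact 2.1.1, with $b=x$.

Suppose $u$ is a regular descendant of $w_R$ that dominates $T_j$, that $T_j\subseteq A_u$, and that some member $\xi$ of $\mathbf x_j$ is settled at $u$. For $j=0$ this holds with $u=w_R$.

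Let $f$ be another member of $\mathbf x_j$. Corollary 4.5.2 and Lemma 5.5, followed if necessary by completion, give a regular descendant that agrees with $v$ on $f$. Remark 5.6 then settles $f$. So we may assume that all of $\mathbf x_j$ is settled at $u$.

If $j=n$, then $a$ is settled, since units of $T_n$ have constant initial forms. Otherwise apply Remark 5.6 to $T_j[\mathfrak p_j/e]$, where $e\in\mathbf x_j$ generates $\mathfrak p_jT_{j+1}$. Then $u^\sharp$ dominates $T_{j+1}$, and $T_{j+1}\subseteq A_{u^\sharp}$. A unit multiple of $e$ is a boundary parameter in $\mathbf x_{j+1}$, and it is settled. So the induction continues. ∎

## 6. Valuations of rational rank one

Proposition 6.1 removes the nonregular steps left by Theorem 5.3.

**Proposition 6.1.** *Let $w_0$ and $u_0$ be regular bidiscs, with $u_0$ a descendant of $w_0$. Then they have a common regular descendant.*

*Proof.* Consider pairs $w\le u$, where $w$ is a regular descendant of $w_0$ and $u$ is a semiregular descendant of $u_0$. By Theorem 5.3, $u$ is a descendant of every bidisc between $w_0$ and $u$. Looking at the first step gives:

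$(*)$ If $w_1\neq u$ is a bidisc with $w_0\le w_1\le u$, then some variable of $G_{w_1}$ has constant image in $G_u$.

Define
$$\delta(w,u)=[k_u:k_w]\cdot\min\deg_uP,$$
where $P$ ranges over the nonconstant univariate elements in the image of $G_w\to G_u$. Put $\delta(w,u)=\infty$ if there are none. Choose a pair with $\delta$ least. Replacing $w$ by a regular descendant that is still at most $u$ does not increase $\delta$.

*Step 1: advancing $w$.* If $w=u$ we are done. Otherwise $(*)$ gives $G_w=k_w[Y,Z]$, where $Y$ has constant image. Take a step $[w;\phi,u(\phi)]$ in the direction $Y$. If the result is regular and $Z$ also has constant image, take a second step of the same kind in the direction $Z$. Repeat this round as long as the results are regular and different from $u$.

A completed round kills the kernel of $G_w\to G_u$. So it raises the value of every $a\in A$ with $w(a)<u(a)$. All values stay in the cyclic group $\Gamma_w+\Gamma_u$. After enough rounds the image would contain two independent variables of $G_u$, which forces equality with $u$.

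So either we reach $u$ and are done, or we meet a nonregular step. We may therefore assume that
$$w_1=[w;\phi,u(\phi)]\le u$$
is nonregular. Write $G_{w_1}=k[H,Z]$, where $k[Z]$ is the image of $G_w$. Let $\bar H,\bar Z$ be the images in $G_u$. They are univariate by Theorem 4.3.

*Step 2: comparing degrees.* Since $w_1$ is nonregular, $u(\phi)<v(\phi)$. Apply Lemma 5.5 to $\phi$ to obtain $u'$. Then $w'=[w;\phi,v(\phi)]$ is a regular descendant of $w_0$, with $w'\le u'$ and $k_{w'}=k$. The element $\operatorname{in}_{u'}\phi$ is in the image of $G_{w'}$. By minimality of $\delta$ and Lemma 5.5,
$$\delta(w,u)\le\delta(w',u')\le[k_u:k]\deg_u\bar H .$$
Thus $\delta(w,u)$ is finite. So $\bar Z$ is nonconstant and $\delta(w,u)\ge[k_u:k]\deg_u\bar Z$. We conclude that
$$0<\deg_u\bar Z\le\deg_u\bar H .$$

*Step 3: conclusion.* On the image of $G_{w_1}$, the function $\deg_u$ is an ordinary polynomial degree. Indeed, it is total degree if $u$ is nonregular. If $u$ is regular, then $w_1\ne u$, so the image is algebraic over $k_u[\bar Z]$ and lies in the polynomial ring in one variable of $G_u$.

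By Lemma 4.2.2, a variable $\Theta\notin k[Z]$ of $G_{w_1}$ is $cH^n$ plus terms of lower total degree. By Step 2 its image has degree $n\deg_u\bar H>0$. Variables lying in $k[Z]$ also have nonconstant image. So $(*)$ forces $w_1=u$.

In particular $u$ is nonregular. One of the variables $H_u,Z_u$ is not in $k[Z]$, and it has degree $1$. The preceding paragraph then gives $\deg_u\bar H=1$. The weight of $\bar H$ is not in $\Gamma_u^*$, so $\bar H$ is a constant times $H_u$.

The last assertion of Lemma 5.5, with $t=w'$, gives $u'\le w'$. Hence $u'=w'$. This bidisc is regular, so it is a regular descendant of both $w_0$ and $u_0$. ∎

**Theorem 6.2.** *Assume Setting 3.2. Let $S\supseteq R$ be a regular local ring, essentially of finite type over $R$ and dominated by $V$. Then $R$ and $S$ have a common transform.*

*Proof.* We first find a realized bidisc $u\ge w_R$ such that $T_u$ is a transform of $S$.

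Write $S$ as a localization of $R[a_1/b,\dots,a_m/b]$, with $a_i,b\in R$. Setting 3.2 also applies to $S$, with $A'=S[1/x']$ for a parameter $x'$ of $S$. By Proposition 5.7 there is a regular descendant $u$ of $w_S$ at which $x,y,z,b$ are settled. It is realized, and its local ring is a transform of $S$.

We have $A\subseteq A'_u$. So $u\le v$ on $A$, and $\operatorname{gr}_uA\subseteq\operatorname{gr}_uA'$. Each element of $S$ is $r/r'$ with $r,r'\in R$, where $r'$ is a power of $b$ times a unit of $S$. In particular $\operatorname{in}_ur'$ is constant. For the element $x'$, the numerator has constant initial form too. So every element of $A'$ is a fraction over $R$ whose denominator has constant initial form.

The ring $k_u\cap\operatorname{gr}_uA$ is finite over $k_0$, so it is a graded field. It follows that $\operatorname{gr}_uA=\operatorname{gr}_uA'$, and that $\mathfrak P_u$ and $T_u$ are the same for $A$ and $A'$. Thus $u$ is a realized bidisc for $R$. Since $u$ agrees with $v$ on $x,y,z$, Lemma 3.1 gives $w_R\le u$.

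Write $u=v(\xi)\operatorname{ord}_\xi$, and write $T_u$ as a localization of $R[c_1,\dots,c_l]$. By Proposition 5.7 and Remark 5.6, some regular descendant $t$ of $w_R$ dominates $T_u$ and has $t(\xi)=v(\xi)$. As $A\subseteq T_u[1/\xi]$, we have $u\le t$.

By Theorem 5.3, $t$ is a descendant of $u$. By Proposition 6.1, $u$ and $t$ have a common regular descendant $t'$. By Proposition 3.4, $T_{t'}$ is a transform of $T_u$ and of $T_{w_R}$, and hence of $S$ and of $R$. ∎

## 7. The remaining valuations

Let $R,S,V$ be as in Theorem 1.1. We may replace either ring by a transform. By Lemma 2.3, after any such replacement of $R$ we may assume $R\subseteq S$. In the next two propositions, $\dim R=3$ and $\kappa_V$ is algebraic over $\kappa_R$. The value group need not be archimedean.

**Proposition 7.1.** *If $v$ has rational rank two, then $R$ and $S$ have a common transform.*

*Proof.* By Fact 2.1.1 we may assume that $R$ has parameters $x_1,x_2$ with rationally independent values, and that these are units times monomials in regular parameters $y_1,y_2,y_3$ of $S\supseteq R$. Apply Lemma 2.3 to a nontrivial Laurent monomial of value zero in the $y_i$. One parameter must be deleted on the way. So we may assume that only $y_1$ and $y_2$ occur in $x_1$ and $x_2$.

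Let $S=S_0\subset S_1\subset\cdots$ be the infinite sequence of elementary transforms of the pair $y_1,y_2$, and let $\mathfrak p_i\subset S_i$ be generated by the current pair. All the rings $S_i/\mathfrak p_i$ are the same DVR $O$. Put $\tilde S=\bigcup S_i$. Call an element *monomial* if it is a unit of $\tilde S$ times a Laurent monomial in $y_1,y_2$. By Lemma 2.3, monomial elements of nonnegative value lie in $\tilde S$.

Apply Fact 2.1.2 in $(S_i)_{\mathfrak p_i}$ and increase $i$. This shows that each nonzero element of $\tilde S$ is a monomial element times some $g\in S_i\setminus\mathfrak p_i$. Hence $\bigcup(S_i)_{\mathfrak p_i}$ is the ring of a valuation $w$ that agrees with $v$ on monomial elements. Its residue field is the quotient field of $O$.

The element $y_3$ is not monomial, since $w(y_3)=0$. Write $y_3=a/a'$ with $a,a'\in R$, and apply Fact 2.1.1 to $R$ and $aa'$, with $b=x_1x_2$. If $T_j\subseteq\tilde S$ and all of $\mathbf x_j$ is monomial, then $T_{j+1}\subseteq\tilde S$ and the boundary parameters of $T_{j+1}$ are monomial. So there is a first $j$ for which $\mathbf x_j$ has a nonmonomial member $z$. The boundary parameters of $T_j$ are monomial and their values span a group of rank two, so they are the other two members.

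Replace $R$ by $T_j$. Now $R\subseteq\tilde S$ and $\mathfrak m_R=(x_1,x_2,z)$, where $x_1,x_2$ are monomial with independent values. Also $z$ is a monomial element times some $g$ whose image $\bar g$ is a nonzero nonunit of $O$.

Suppose $w(z)>0$. Then $w$ dominates $R$ and $\kappa_R\subseteq O$. Let $n\ge1$ be least such that $nw(z)=w(x^\beta)$ for some Laurent monomial $x^\beta$ in $x_1,x_2$. The residue $\zeta$ of $z^n/x^\beta$ is a unit of $O$ times $\bar g^n$, so it is transcendental over $\kappa_R$.

It follows that the $w$-initial forms of $x_1,x_2,z$ are algebraically independent over $\kappa_R$. By Fact 2.1.2 they generate $\operatorname{gr}_wR$, so the residue field of $w$ is $\kappa_R(\zeta)$. Therefore $O=\kappa_R[\zeta]_{(\zeta)}$, and $n=1$.

Use elementary transforms of $x_1,x_2$ to make $\beta$ nonnegative. Since $v(z)>v(x^\beta)$, transforms with centers $(x_i,z)$ then replace $z$ by $z/x^\beta$. All these rings lie in $\tilde S$. We may therefore assume $w(z)=0$.

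Choose $i$ so large that $R\subseteq S_i$ and $x_1,x_2$ are units of $S_i$ times monomials in the current pair. Then $(S_i)_{\mathfrak p_i}$ dominates $R_{(x_1,x_2)}$. By Fact 2.1.4 it is an iterated quadratic transform of that ring along $w$. These quadratic transforms are localizations of the elementary transforms of $x_1,x_2$.

So some transform $R'$ of $R$, with regular parameters $x_1',x_2',z$, satisfies $R'_{(x_1',x_2')}=(S_i)_{\mathfrak p_i}$. The $x_j'$ are units of $S_i$ times Laurent monomials in the current pair, and they generate the maximal ideal of $(S_i)_{\mathfrak p_i}$. Hence they are that pair, up to order and units of $S_i$. Thus $R'\subseteq S_i$, and $\mathfrak m_{R'}S_i=\mathfrak p_i+zS_i$ is $\mathfrak m_{S_i}$-primary. Fact 2.1.3 gives $R'=S_i$. ∎

The next reduction to the toric case is the familiar one from characteristic zero [7], [10].

**Proposition 7.2.** *If $v$ has rational rank three, then $R$ and $S$ have a common transform.*

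*Proof.* We may assume that $R$ has regular parameters $x_i$ with independent values, and that these are units times monomials in regular parameters $y_j$ of $S\supseteq R$. By Fact 2.1.2, the $v(x_i)$ generate the value group $M$. So the matrix of exponents is unimodular, and the units can be absorbed into the $y_j$.

We now have two bases of $M$ consisting of positive elements. An elementary transform subtracts one basis element from a larger one. It suffices to make the bases equal by such moves. The resulting transforms $R'\subseteq S'$ then have the same regular parameters, so they are equal by Fact 2.1.3.

If $M$ is archimedean, apply Fact 2.1.5 to the dual cones.

For ordered lattices of rank at most two, the corresponding assertion is elementary. By the proof of Lemma 2.3 we may assume that the first basis is a nonnegative combination of the second. A nonnegative unimodular $2\times2$ matrix is either a permutation matrix or has one row entrywise at least the other. So moves on the first basis reduce it to the second.

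If $M$ is not archimedean, it has a nonzero proper convex subgroup $M_0$. By Lemma 2.3 and convexity, we may assume that each basis contains a basis of $M_0$. Apply the preceding paragraph to $M_0$ and to $M/M_0$. The bases now share their members in $M_0$, and their other members agree modulo $M_0$. Subtracting shared members on one side or the other makes them equal. ∎

*Proof of Theorem 1.1.* If $\kappa_V$ is transcendental over $\kappa_R$, then Lemma 2.3 and Fact 2.1.3 give a transform of $R$ of dimension at most two.

Suppose $\dim R\le2$, and arrange $R\subseteq S$. If $\dim S=2$, apply Fact 2.1.4. If $\dim S\le1$, then $S=V$, and $S$ is a transform of $R$ by Lemma 2.3.

In the remaining case, $\dim R=3$ and $\kappa_V$ is algebraic over $\kappa_R$. By Abhyankar's inequality [1], $v$ has rational rank one, two or three. These cases are Theorem 6.2, Proposition 7.1 and Proposition 7.2. ∎

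## 8. An example and consequences

Example 8.1, in the spirit of [15] and [17], shows that both rings may need to be transformed even when the exceptional locus is a single regular divisor.

**Example 8.1.** Let $k$ be a field, let $S=k[s,f,c]_{(s,f,c-1)}$, and put
$$x=s^2c,\qquad y=s+f^2c,\qquad z=sfc,\qquad R=k[x,y,z]_{(x,y,z)}.$$
Then $s=y-z^2/x$, $c=x/s^2$ and $f=sz/x$. So $S[1/s]$ is a localization of $R$.

If $S$ were a transform of $R$, then $\mathfrak pS$ would be principal for some prime $\mathfrak p$ of $R$ of height at least two. The only minimal prime of $\mathfrak pS$ would be $sS$. This forces $\mathfrak p=sS\cap R=(x,z)R$. But $(x,z)S=s\,(s,f)S$ is not principal.

Induction on Theorem 1.1 gives the three-dimensional replacement for a branch of the quadratic tree.

**Corollary 8.2.** *Let $R$ be an excellent 3-dimensional regular local ring dominated by $V$. Any finitely many regular local overrings, essentially of finite type over $R$ and dominated by $V$, have a common transform that is also a transform of $R$.*

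**Corollary 8.3.** *Let $X$ and $Y$ be regular integral schemes of dimension three with the same function field $F$, proper over an excellent subring $D$ of $F$. There are finitely many regular integral schemes $U_1,\dots,U_n$ such that:*

1. *each $U_i$ maps to both $X$ and $Y$ by a composite of open immersions and blowups with regular centers, inducing the identity on $F$;*
2. *every valuation ring of $F$ containing $D$ has a center on some $U_i$.*

*Proof.* Given $V$, apply Theorem 1.1 to its centers on $X$ and $Y$. By excellence, each center of a monoidal transform extends to a regular closed subscheme of an open neighborhood. The two resulting schemes have the same local ring at the center of $V$, so they share a neighborhood of that point. The valuation rings with a center on this neighborhood form an open subset of the Zariski–Riemann space, and that space is quasicompact. ∎

We do not prove that the $U_i$ can be replaced by one proper scheme. This leaves the global problem.

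**Question 8.4.** Does every birational map of smooth projective threefolds in positive characteristic factor into blowups and blowdowns with smooth centers?
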